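\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{\Large Self-similar blow-up for the fully parabolic Keller-Segel system in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study finite time singularities of the doubly parabolic Keller-Segel system \eqref{KSu}-\eqref{KSv} in $\R^d$. For every $d\ge3$ and every relaxation time $\e>0$, we prove that the system without degradation $(\alpha=0)$ has a smooth, positive, radially decreasing backward self-similar solution. The proof is a shooting argument for the inverse Laplace transforms of the cumulated densities. We deduce that, with or without degradation $(\alpha\ge0)$, there are smooth compactly supported initial data whose solution blows up at a single point, at the self-similar rate $(T-t)^{-1}$, and has a final profile equivalent to a multiple of $|x|^{-2}$.
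\end{abstract}\section{Introduction}
The subject of this paper is the formation of singularities in the parabolic-parabolic Keller-Segel system
\begin{eqnarray}
u_t&=&\Delta u-\nabla\cdot(u\,\nabla v)\,,\label{KSu}\\
\e\,v_t&=&\Delta v+u-\alpha\,v\,,\label{KSv}
\end{eqnarray}
posed in $\R^d$ with $d\ge3$, $\e>0$ and $\alpha\ge0$.

For $\alpha=0$, the system is preserved by the scaling
\begin{equation}\label{scaling}
u_\lambda(x,t)=\lambda^2u(\lambda x,\lambda^2t)\,,\qquad v_\lambda(x,t)=v(\lambda x,\lambda^2t)\,,
\end{equation}
and by the addition of constants to $v$. A blow-up at time $T$ is said to be of type I if it takes place at the rate suggested by \eqref{scaling}, that is, if $(T-t)\|u(t)\|_{L^\infty}$ remains bounded. The model examples are the backward self-similar solutions.

In the parabolic-elliptic case $\e=0$, such solutions have been known since the late nineties \cite{HMV,BCKSV,Sen}. One of them is explicit, and there are infinitely many when $3\le d\le9$ \cite{NWZ}. Their stability is analyzed in \cite{GS,CZ,LSZ} and their role in type I blow-up in \cite{GMS}. Final profiles of size $|x|^{-2}$ are obtained in \cite{SW,CS}. Much of this theory uses the fact that, for $\e=0$, the radial problem is a single parabolic equation for the mass contained in a ball.

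That reduction is lost when $\e>0$. In the plane, blow-up solutions were constructed in \cite{HV,Sch}, and radial blow-up is never of type I \cite{Miz}. For $d\ge3$, Winkler proved that radial solutions can blow up in finite time, in a ball \cite{W13} and in the whole space \cite{W20a}; see \cite{LZ} for a recent criterion. His energy argument proceeds by contradiction and does not identify the rate. Concerning the shape of the singularity, \cite{W20b} gives the upper bound $C|x|^{-d(d-1)-\eta}$ for any $\eta>0$. To our knowledge, it was not known for any $\e>0$ and $d\ge3$ whether backward self-similar solutions exist, or whether type I blow-up occurs at all. We answer both questions for all $\e>0$ and all $d\ge3$.

Our first result is the existence of a backward self-similar solution whose density profile $U$ is smooth, positive and decreasing, and behaves like $A|x|^{-2}$ at infinity (see Theorem \ref{th:profile}). The starting point is the method by which Corrias, Escobedo and Matos \cite{CEM} proved the uniqueness of \emph{forward} self-similar solutions in the plane. Following \cite{BKLN,BCD}, they write the profile equations as a shooting problem for cumulated densities, in which the relaxation time produces a memory term. They then examine the first point where two cumulated densities meet, and estimate the memory term by means of the monotonicity available up to that point \cite[Lemma 3.4]{CEM}.

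For backward profiles this cannot be done directly. Both equations have exponentially growing modes, and the memory term depends on the values of $U$ up to infinity. We overcome this by looking for $U$ as a superposition of Gaussians. In the Laplace variable, the cumulated densities solve a Volterra initial value problem with two shooting parameters, and the argument at the first contact point applies again. It shows that a trajectory cannot touch the boundary of a natural cone without leaving it. A topological lemma then provides a trajectory that never leaves.

The self-similar solution has infinite mass. Our second result shows that it nevertheless describes the blow-up of solutions with smooth, non-negative, compactly supported data, also when $\alpha>0$ (see Theorem \ref{th:finite}). These solutions satisfy
\[
\lim_{t\to T}\,(T-t)\|u(t)\|_{L^\infty(\R^d)}=U(0)\qquad\text{and}\qquad\lim_{x\to0}|x|^2u(x,T)=A\,.
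\]
The case $d=3$, $\e=\alpha=1$, which is the classical model in physical space, is included.

Section \ref{sec:profile} contains the construction of the profile, and Section \ref{sec:finite} that of the solutions with finite mass. The well-posedness of the Volterra problem is proved in the Appendix.

\section{Existence of backward self-similar solutions ($\alpha=0$)}
\label{sec:profile}
We look for solutions of \eqref{KSu}-\eqref{KSv} with $\alpha=0$ of the form
\begin{equation}\label{ss}
u_*(x,t)=\frac{U(\xi)}{T-t}\,,\qquad v_*(x,t)=V(\xi)-\kappa\log(T-t)\,,\qquad\xi=\frac x{\sqrt{T-t}}\,,
\end{equation}
where the constant $\kappa$ is one of the unknowns. The profile must satisfy
\begin{eqnarray}
\Delta U-\nabla\cdot(U\,\nabla V)&=&U+\tfrac12\,\xi\cdot\nabla U\,,\label{PU}\\
\Delta V+U&=&\e\left(\kappa+\tfrac12\,\xi\cdot\nabla V\right).\label{PV}
\end{eqnarray}

\begin{theorem}[Self-similar profile]\label{th:profile}
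Let $d\ge3$ and $\e>0$. There exist $\kappa>1$, $A>2\kappa(d-2)$ and a radial solution $(U,V)\in(C^\infty(\R^d))^2$ of \eqref{PU}-\eqref{PV} such that $U$ is a positive, completely monotone function of $|\xi|^2$, $\xi\cdot\nabla V\le-c\min\{|\xi|^2,1\}$ for some $c>0$, and
\begin{equation}\label{tails}
\lim_{|\xi|\to\infty}|\xi|^2\,U(\xi)=A\,,\qquad\lim_{|\xi|\to\infty}\xi\cdot\nabla V(\xi)=-2\kappa\,.
\end{equation}
\end{theorem}

We regard radial functions as functions of $y=|\xi|^2$, and introduce the cumulated densities of $U$ and of $-\Delta V$ in their scale invariant form,
\[
Z(y):=\frac{|\xi|^{2-d}}{|\mathbb S^{d-1}|}\int_{B(0,|\xi|)}U\,,\qquad S(y):=-\xi\cdot\nabla V(\xi)\,.
\]
Consider the ODE system
\begin{eqnarray}
&&2\,U'+\frac{S\,U}y=Z'\,,\label{ode1}\\
&&U=2Z'+(d-2)\frac Zy=2S'+(d-2)\frac Sy+\frac\e2\,(2\kappa-S)\,.\label{ode2}
\end{eqnarray}
It implies \eqref{PU}-\eqref{PV} for $\xi\ne0$. Indeed, \eqref{ode1} reads $\nabla U-U\nabla V=Z'\xi$, and $\nabla\cdot(Z'\xi)=dZ'+2yZ''=(yU)'$, which gives \eqref{PU}. Equation \eqref{PV} follows from \eqref{ode2} and $-\Delta V=2S'+(d-2)S/y$.

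Let $\hat f(y):=\int_0^\infty{\rm e}^{-sy}f(s)\,ds$ and, in this section, $f*g(s):=\int_0^sf(s-t)g(t)\,dt$. We seek $Z=y\,\hat a$ and $S=y\,\hat b$, and we set
\[
\nu:=\frac{d-2}2\,,\quad\theta:=\frac\e4\,,\quad p:=-a'\,,\quad q:=-b'\,,\quad h:=a-b\,,\quad n:=\nu a+sp\,.
\]
With $a_0=a(0)$ and $b_0=b(0)$, we have $Z=a_0-\hat p$, $S=b_0-\hat q$ and $U=2\hat n$. If $\kappa=b_0/2$, system \eqref{ode1}-\eqref{ode2} is then the Laplace transform of
\begin{equation}\label{volt}
s\,(p+4n)=2\,b*n\,,\qquad n=\nu a+sp=\nu b+(s+\theta)\,q\,.
\end{equation}
This is an initial value problem with shooting parameters $(a_0,b_0)$. We shall often use it in the form
\begin{eqnarray}
(s+4s^2)\,p&=&2\,b*n-4\nu s\,a\,,\label{eqp}\\
(s+\theta)\,q&=&\nu h+sp\,,\label{eqq}\\
(s+\theta)\,h'&=&\nu h-\theta p\,.\label{eqh}
\end{eqnarray}
In particular $p(0)=2\nu a_0(b_0-2)$. The constant solution $a=b=2$ corresponds to the singular steady state $u=2(d-2)|x|^{-2}$.

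To treat large parameters by rescaling, we embed \eqref{volt} in the family
\begin{equation}\label{family}
s\,(p+4\lambda n)=2\gamma\,b*n\,,\qquad n=\nu a+sp\,,\qquad(\theta+\lambda s)\,q=\ell\,n-\nu\lambda\,b\,,
\end{equation}
which reduces to \eqref{volt} for $\lambda=\gamma=\ell=1$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lm:wp}
For $(\lambda,\gamma,\ell)\in[0,1]^3$ and $(a_0,b_0)\in\R^2$, system \eqref{family} has a unique solution $(a,b)\in(C^1[0,\infty))^2$. In the $C^1$ norm of any bounded interval, it depends continuously on the five parameters and smoothly on $(a_0,b_0)$. Moreover, $p\in C^1(0,\infty)$.
\end{lemma}

For the solution of \eqref{volt} with parameters in
\[
\mathcal D:=\{(a_0,b_0)\,:\,2\le b_0\le a_0\}\setminus\{(2,2)\}\,,
\]
we define the first contact point
\[
s^*:=\inf\{s\ge0\,:\,\min\{b(s),h(s),p(s)\}\le0\}\in[0,\infty]\,.
\]
Thus $s^*=0$ exactly when $b_0=2$ or $a_0=b_0$. On $[0,s^*)$, the functions $a$, $n$ and $q$ are also positive, the last one by \eqref{eqq}. Our aim is to find parameters for which $s^*=\infty$. We first show that every contact is a true exit.

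\begin{lemma}[First contact]\label{lm:contact}
Let $(a_0,b_0)\in\mathcal D$ and assume $s^*<\infty$. Then $\min\{b,h,p\}<0$ on a right neighborhood of $s^*$, the functions $b$, $h$, $p$ do not all vanish at $s^*$, and $s^*$ is continuous at $(a_0,b_0)$. If $s^*>0$ and $p(s^*)=0$, then
\begin{equation}\label{mean}
\int_0^{s^*}b(t)\,dt<2\,s^*\,.
\end{equation}
\end{lemma}

\begin{proof}
{\sl First step : $s^*=0$.} Here $b(0)>0$. If $a_0=b_0>2$, then $h(0)=0$ and $h'(0)=-p(0)<0$. If $a_0>b_0=2$, then $p(0)=0$ and $q(0)>0$, so that
\[
a=a_0+o(s)\,,\qquad n=\nu a_0+o(s)\,,\qquad b=2-q(0)s+o(s)\,.
\]
The right hand side of \eqref{eqp} equals $-\nu a_0q(0)s^2+o(s^2)$. Hence $p<0$ for small $s>0$.

{\sl Second step : $s^*>0$ and $p(s^*)>0$.} By \eqref{eqq}, $b'(s^*)<0$. By \eqref{eqh}, $h'(s^*)<0$ if $h(s^*)=0$. Whichever of $b$ and $h$ vanishes at $s^*$ therefore changes sign.

{\sl Third step : $s^*>0$ and $p(s^*)=0$.} Put $n^*:=n(s^*)=\nu a(s^*)$. Since $a$ decreases on $[0,s^*]$, we have
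\begin{equation}\label{nmin}
n(t)\ge\nu a(t)>n^*\,,\qquad 0\le t<s^*\,.
\end{equation}
Equation \eqref{volt} gives $2s^*n^*=b*n(s^*)>0$. Thus $b(s^*)+h(s^*)=a(s^*)>0$, and \eqref{mean} follows from \eqref{nmin}. As $b$ decreases, $b(s^*)<2$.

We now differentiate \eqref{eqp} at $s=s^*$, using $(b*n)'=b_0n-q*n$. The memory term is estimated by \eqref{nmin}, namely $q*n(s^*)\ge n^*(b_0-b(s^*))$. We get
\[
(s^*+4(s^*)^2)\,p'(s^*)=2(b_0-2)\,n^*-2\,q*n(s^*)\le2\,(b(s^*)-2)\,n^*<0\,,
\]
and $p$ changes sign.

Finally, $\min\{b,h,p\}$ is positive before $s^*$ and negative just after it. The continuity of $s^*$ then follows from Lemma \ref{lm:wp}.
\end{proof}

The next two lemmas describe the exit near the singular steady state and for large parameters.

\begin{lemma}\label{lm:small}
There exists $\delta\in(0,1)$ such that $s^*<\infty$ and $b(s^*)>0$ whenever $(a_0,b_0)\in\mathcal D$ and $a_0\le2+\delta$.
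\end{lemma}

\begin{proof}
By Lemma \ref{lm:wp}, it is enough to prove that $s^*$ is bounded near $(2,2)$. Suppose that $s^*\to\infty$ along a sequence of parameters tending to $(2,2)$. Along a subsequence, $(a-2,b-2)/(a_0-2)$ converges in $C^1_{loc}[0,\infty)$ to a solution of \eqref{volt} linearized at $(2,2)$.

In the rest of this proof, the letters $a,b,p,q,h$ refer to this limit. It satisfies $a(0)=1$, $p\ge0$ and $h\ge0$, as well as the linear equations \eqref{eqq}-\eqref{eqh}. In particular $q\ge0$. With $z:=sp$, the linearization of \eqref{eqp} is
\[
(1+4s)\,z=4\nu\int_0^sb+4(\nu+1)\int_0^sz\,.
\]
Hence $z'(0)=p(0)=4\nu\,b(0)$. Differentiating twice, we find
\[
\left((s+\tfrac14)^{1-\nu}z'\right)'=-\nu\,(s+\tfrac14)^{-\nu}q\le0\,.
\]
If $z'$ were negative somewhere, we would have $z'\le-c\,(s+\frac14)^{\nu-1}$ from then on, and $z$ would become negative. Therefore
\begin{equation}\label{zprime}
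z'(s)\ge\nu\,(s+\tfrac14)^{\nu-1}\int_s^\infty(t+\tfrac14)^{-\nu}q(t)\,dt\,,\qquad s\ge0\,.
\end{equation}
If $p(0)=0$, then $q\equiv0$ by \eqref{zprime}. But in that case $b(0)=0$, $h(0)=1$ and $q(0)=\nu/\theta$, a contradiction. So $p(0)>0$. Since $z$ is non-decreasing, $p>0$ on $[0,\infty)$.

We claim that $I:=\inf p$ is positive. By \eqref{eqq}, $q(t)\ge z(t)/(t+\theta)$. Assume that $z(t)\ge z(s)(t/s)^\mu$ for some $\mu\ge0$ and all large $s\le t$. Then \eqref{zprime} gives
\[
\mu<\nu\qquad\text{and}\qquad\liminf_{s\to\infty}\frac{s\,z'(s)}{z(s)}\ge\frac\nu{\nu-\mu}\,.
\]
The assumption holds with $\mu=0$. The conclusion for $\mu=0$ shows that it also holds with $\mu=\frac12$. Consequently $\liminf sz'/z>1$, the function $p=z/s$ is eventually increasing, and the claim follows.

By \eqref{eqh}, $((s+\theta)^{-\nu}h)'\le-\theta I(s+\theta)^{-\nu-1}$. Integrating over $(s,\infty)$ and using $h\ge0$, we get $\nu h\ge\theta I$. Then \eqref{eqq} gives $q\ge I$. Inserting this into \eqref{zprime}, we find that $\nu>1$ and $z'\ge\frac\nu{\nu-1}I$. Thus $p\ge\frac\nu{\nu-1}I$ everywhere, which contradicts the definition of $I$.
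\end{proof}

\begin{lemma}\label{lm:large}
There exist $a_1>b_1>3$ such that:
\begin{enumerate}
\item if $b_0=b_1\le a_0$, then $s^*<\infty$ and $p(s^*)>0$;
\item if $a_0=a_1$ and $2\le b_0\le b_1$, then $s^*<\infty$ and $h(s^*)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\sl First step : a limit problem.} We prove that if $\lambda=0$, $\max\{\gamma,\ell\}=1$ and $a_0=b_0=1$, the solution of \eqref{family} cannot satisfy $a,b,p\ge0$ on $[0,\infty)$. Assume that it does. The equations are
\begin{equation}\label{limit}
sp=2\gamma\,b*n\,,\qquad n=\nu a+sp\,,\qquad\theta q=\ell n\,.
\end{equation}
If $\gamma=0$, then $p=0$ and $q=\nu/\theta$, so that $b$ becomes negative. Hence $\gamma>0$.

As $a$ is bounded and $p$ is integrable, $0<\hat n(y)<\infty$ for $y>0$. The inequality $n\ge2\gamma\,b*n$ gives $\hat b\le1/(2\gamma)$, so $b$ is integrable. It follows that $\ell>0$ and $b(\infty)=0$. Moreover $n=-\theta b'/\ell$ is integrable, and so is $a\le n/\nu$. In particular $a(\infty)=0$.

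For $f\ge0$ and $j\ge0$, let $M_j(f):=\frac1{j!}\int_0^\infty s^jf\,ds\in[0,\infty]$. Set $m_j:=\gamma M_j(b)$ and $m_{-1}:=\gamma$. By Tonelli's theorem,
\[
M_j(n)=\frac\theta{\gamma\ell}\,m_{j-1}\,,\qquad M_j(sp)=(j+1)M_j(a)=\frac{j+1}{\nu+j+1}\,M_j(n)\,.
\]
Applying $M_j$ to the first equation in \eqref{limit}, we obtain
\begin{equation}\label{rec}
c_j\,m_{j-1}=\sum_{i=0}^jm_i\,m_{j-1-i}\,,\qquad c_j:=\frac{j+1}{2(\nu+j+1)}\,,\qquad j\ge0\,.
\end{equation}
By induction, all the $m_j$ are finite. They are positive, and $m_0=c_0$. For $j\ge1$, put $r_j:=m_j/m_{j-1}$. Then \eqref{rec} reads
\[
\gamma\,r_j=c_j-\Sigma_j\,,\qquad\Sigma_j:=\sum_{i=0}^{j-1}\frac{m_i\,m_{j-1-i}}{m_{j-1}}\,.
\]
If $r_1\ge\dots\ge r_j$, then
\[
\Sigma_{j+1}=m_0+\sum_{i=0}^{j-1}\frac{m_i\,m_{j-1-i}}{m_{j-1}}\,\frac{r_{j-i}}{r_j}\ge c_0+\Sigma_j\,.
\]
On the other hand,
\[
c_{j+1}-c_j=\frac\nu{2(\nu+j+1)(\nu+j+2)}<c_0\,,
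\]
and therefore $r_{j+1}<r_j$. By induction, $\Sigma_j\ge jc_0$ for every $j$. Hence $\gamma r_j\le\frac12-jc_0$, which is negative for large $j$. This is a contradiction.

{\sl Second step : rescaling.} For $(a_0,b_0)\in\mathcal D$, let $L:=\max\{b_0,a_0/b_0\}\ge\sqrt{a_0}$ and
\[
\bar a(s):=\frac{a(s/L)}{a_0}\,,\qquad\bar b(s):=\frac{b(s/L)}{b_0}\,.
\]
Then $(\bar a,\bar b)$ solves \eqref{family} with initial values $(1,1)$ and
\[
\lambda=\frac1L\,,\qquad\gamma=\frac{b_0}L\,,\qquad\ell=\frac{a_0}{b_0L}\,,\qquad\max\{\gamma,\ell\}=1\,.
\]
There exists $C_1>3$ such that $Ls^*\le C_1$ whenever $a_0\ge C_1$. Otherwise, by Lemma \ref{lm:wp}, a sequence with $a_0\to\infty$ and $Ls^*\to\infty$ would converge to a solution excluded by the first step.

By the same lemma, $|\bar b'|$ is bounded on $[0,C_1]$, uniformly in the parameters. Since $\bar b(0)=1$ and $\bar b\ge0$ on $[0,Ls^*]$, there is a constant $c>0$ such that
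\[
\int_0^{s^*}b(t)\,dt\ge c\,b_0\,s^*\qquad\text{whenever }a_0\ge C_1\,.
\]
Take $b_1:=\max\{C_1,2/c\}$. If $b_0=b_1$, inequality \eqref{mean} fails and $p(0)>0$. This proves the first assertion.

Finally, if $b_0\le b_1$ and $a_0\to\infty$, then $\lambda\to0$ and $\gamma\to0$, so that $\bar a\to1$ uniformly on $[0,C_1]$. For large $a_0$ we get $a(s^*)\ge a_0/2>b_1\ge b(s^*)$, which is the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:profile}]
{\sl First step : a trajectory with $s^*=\infty$.} We use the lemma of Knaster, Kuratowski and Mazurkiewicz \cite{KKM} in the following form: if three closed sets cover a triangle, and the $i$-th set does not meet the $i$-th side, then the three sets have a common point.

Consider the pentagon
\[
\Pi:=\{(a_0,b_0)\,:\,2\le b_0\le b_1\,,\ \ \max\{b_0,2+\delta\}\le a_0\le a_1\}\subset\mathcal D\,,
\]
and suppose that $s^*<\infty$ throughout $\Pi$. By Lemma \ref{lm:contact}, the three subsets of $\Pi$ defined by $b(s^*)=0$, $p(s^*)=0$ and $h(s^*)=0$ are closed, cover $\Pi$, and have no common point. Now $\partial\Pi$ is the union of three consecutive closed arcs:
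\begin{itemize}
\item the side $a_0=2+\delta$, where $b(s^*)>0$ by Lemma \ref{lm:small};
\item the sides $a_0=b_0$ and $b_0=b_1$, where $p(s^*)>0$, respectively because $s^*=0$ and by Lemma \ref{lm:large};
\item the sides $a_0=a_1$ and $b_0=2$, where $h(s^*)>0$, respectively by Lemma \ref{lm:large} and because $s^*=0$.
\end{itemize}
Mapping $\Pi$ homeomorphically onto a triangle with these arcs as sides, we reach a contradiction. Hence there are parameters $2<b_0<a_0$ for which $a$, $b$, $h$, $p$, $q$ and $n$ are positive on $[0,\infty)$. We fix them from now on.

The functions $a$ and $b$ are bounded, and $p$ and $q$ are integrable. So $Z=y\hat a$, $S=y\hat b$ and $U=2\hat n$ are well defined for $y>0$, and they solve \eqref{ode1}-\eqref{ode2} with $\kappa=b_0/2>1$.

{\sl Second step : $b(\infty)<2$.} Otherwise $b\ge2$ everywhere. With $J(s):=\int_0^stp(t)\,dt=\int_0^sa-sa(s)$, equation \eqref{eqp} gives
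\[
(1+4s)\,J'\ge4\int_0^sn-4\nu sa=4(\nu+1)\,J\,.
\]
Thus $J\ge c\,s^{\nu+1}$ for $s\ge1$. This is impossible, since $J\le a_0s$ and $\nu>0$.

{\sl Third step : regularity at the origin.} As $Z'=\widehat{sp}>0$, equation \eqref{ode1} gives
\begin{equation}\label{logU}
-(\log U)'\le\frac S{2y}\,.
\end{equation}
Since $S(y)\to b(\infty)<2$ as $y\to0$, we deduce that $U\le Cy^{-\mu}$ near $0$, for some $\mu<1$. From $b<a\le n/\nu$ we get $S/y\le U/(2\nu)$, so the right hand side of \eqref{logU} is integrable at $0$. Hence $U$ is bounded, that is, $n\in L^1(0,\infty)$.

By \eqref{volt}, $2\nu\,sn\le n*n$. It follows by induction that all the moments of $n$, and therefore of $b$, are finite. So $\hat n$ and $\hat b$ belong to $C^\infty[0,\infty)$, and
\[
U(\xi)=2\,\hat n(|\xi|^2)\,,\qquad V(\xi)=-\frac12\int_0^{|\xi|^2}\hat b(y)\,dy
\]
define a smooth solution of \eqref{PU}-\eqref{PV} in $\R^d$. The function $\hat n$ is completely monotone, $\hat b$ is positive on $[0,\infty)$, and $S$ is increasing. As $y\to\infty$, we have $S\to b_0=2\kappa$ and $yU\to2n(0)=(d-2)a_0=:A$. Finally, $A>2\kappa(d-2)$ because $a_0>b_0$.
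\end{proof}

\begin{remark}
For $\e=0$, system \eqref{volt} has the solution $a=b=4\,{\rm e}^{-2(d-2)s}$. It gives
\[
U(\xi)=\frac{4(d-2)(2d+|\xi|^2)}{(2(d-2)+|\xi|^2)^2}\,,
\]
which is the explicit parabolic-elliptic profile of \cite{BCKSV}. The profiles of Theorem \ref{th:profile} share its main features. In particular $Z$ is increasing, so the mass of $u_*(t)$ in any ball centered at the origin increases with time. We do not prove that there is only one profile with these properties.
\end{remark}

\begin{remark}
The representation $Z(y)=\int_0^\infty(1-{\rm e}^{-sy})\,p(s)\,ds$ is the Bernstein transform used by Menon and Pego \cite{MP} for coagulation equations. There it turns a convolution equation into a local one. We use it in the opposite direction, because it builds the decay at infinity into the unknowns.
\end{remark}

\section{Blow-up of solutions with finite mass ($\alpha\ge0$)}
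\label{sec:finite}
We now cut off the tail of the self-similar solution. The perturbation produced by the cut-off, and the one produced by the degradation term, can be compensated by adjusting finitely many parameters. This strategy was used in \cite{CRS} for the semilinear heat equation and in \cite{CZ} for $\e=0$. The version below requires no information on the eigenvalues of the linearized problem.

\begin{theorem}[Type I blow-up]\label{th:finite}
Let $d\ge3$, $\e>0$ and $\alpha\ge0$, and let $(U,V)$ and $A$ be given by Theorem \ref{th:profile}. There exist $T>0$ and non-negative radial functions $u_0,v_0\in C_c^\infty(\R^d)$ such that the corresponding classical solution of \eqref{KSu}-\eqref{KSv} exists on $[0,T)$ and, with $(u_*,v_*)$ as in \eqref{ss}, satisfies
\begin{equation}\label{conv}
(|x|^2+T-t)^{\frac12}\,|u-u_*|+|\nabla v-\nabla v_*|\le C\,(T-t)^{-\frac14}\quad\text{in }\R^d\times[0,T)\,.
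\end{equation}
In particular, $(T-t)\|u(t)\|_{L^\infty(\R^d)}\to U(0)$ as $t\to T$. Furthermore, $u(x,t)\le C(1+|x|^{-2})$, the limit $u(x,T):=\lim_{t\to T}u(x,t)$ exists for $x\ne0$, and
\begin{equation}\label{final}
u(x,T)=A\,|x|^{-2}+O(|x|^{-\frac32})\qquad\text{as }x\to0\,.
\end{equation}
\end{theorem}

\begin{proof}
In this proof, $*$ is the convolution in $\R^d$, $G(t)$ is the heat kernel and $\langle x\rangle:=(1+|x|^2)^{1/2}$. We work with $F=\nabla v$ and with the integral equations
\begin{equation}\label{mild}
\begin{split}
u(t)&=G(t)*u(0)-\sum_i\int_0^t\partial_iG(t-\tau)*(uF_i)(\tau)\,d\tau\,,\\
F(t)&=G(\tfrac t\e)*F(0)+\frac1\e\int_0^t\left[\nabla G(\tfrac{t-\tau}\e)*u(\tau)-\beta\,G(\tfrac{t-\tau}\e)*F(\tau)\right]d\tau\,,
\end{split}
\end{equation}
where $\beta$ stands for the degradation rate. Let $X$ be the space of pairs $W=(u,F)$, with $u$ a radial function and $F$ a radial vector field, such that $\langle x\rangle u$ and $F$ are continuous and vanish at infinity. We set
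\[
\|W\|:=\|\langle x\rangle u\|_{L^\infty}+\|F\|_{L^\infty}\,.
\]
By \eqref{tails}, $W_*:=(U,\nabla V)\in X$. In the sup norm with weight $\langle x\rangle^k$, $k=0,1,2$, and on bounded time intervals, the convolutions with $G(t)$ and $\nabla G(t)$ have norms at most $C$ and $Ct^{-1/2}$ respectively. The rescaling
\[
R_\lambda W(x):=(\lambda^2u(\lambda x),\,\lambda F(\lambda x))
\]
satisfies $\|R_\lambda W\|\le\lambda\|W\|$ for $0<\lambda\le1$.

{\sl First step : the renormalization map.} Let $t_\circ:=1-{\rm e}^{-1}$. For $\beta=0$ and the datum $W_*$, system \eqref{mild} is solved on $[0,t_\circ]$ by $(u_*,\nabla v_*)$ with $T=1$. The system is a quadratic equation in $C([0,t_\circ];X)$. Its linearization at that solution is the identity minus a Volterra operator whose kernel has norm $O((t-\tau)^{-1/2})$, and is therefore invertible.

By the implicit function theorem, for $(W,\beta)$ near $(W_*,0)$ there is a solution on $[0,t_\circ]$ with datum $W$, which depends smoothly on $(W,\beta)$. Let $\mathcal F(W,\beta)$ be the image under $R_{{\rm e}^{-1/2}}$ of its value at time $t_\circ$. Then $\mathcal F(W_*,0)=W_*$, and we may write
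\[
\mathcal F(W_*+w,\beta)=W_*+\mathcal Lw+\mathcal N(w,\beta)\,,
\]
with $\mathcal L$ linear and bounded. If $\|w\|,\|w'\|,|\beta|\le\sigma$ and $\sigma$ is small, then
\begin{equation}\label{N}
\|\mathcal N(0,\beta)\|\le C|\beta|\,,\qquad\|\mathcal N(w,\beta)-\mathcal N(w',\beta)\|\le C\sigma\|w-w'\|\,.
\end{equation}

{\sl Second step : the spectrum of $\mathcal L$.} Let $\mathcal L_0$ be defined in the same way from the linear system
\[
u_t=\Delta u\,,\qquad\e F_t=\Delta F+\nabla u\,.
\]
The flow of this system is bounded on $X$ for $t\in[0,1]$. By scale invariance, $\mathcal L_0^k$ is the flow at time $1-{\rm e}^{-k}$ followed by $R_{{\rm e}^{-k/2}}$. Hence $\|\mathcal L_0^k\|\le C{\rm e}^{-k/2}$.

The operator $\mathcal L-\mathcal L_0$ is compact. Indeed, let $(\varphi,\psi)$ solve the linearization of \eqref{mild} with a datum $w$ such that $\|w\|\le1$. Then $(\mathcal L-\mathcal L_0)w$ is obtained by solving the above linear system with zero data and with the source $-\nabla\cdot(\varphi\nabla v_*+u_*\psi)$ in the first equation. By \eqref{tails},
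\[
|\varphi\nabla v_*+u_*\psi|\le C\langle x\rangle^{-2}\,.
\]
So both components of $(\mathcal L-\mathcal L_0)w$ are bounded by $C\langle x\rangle^{-2}$. They are also bounded in $C^{1/2}(\R^d)$, because $\|\nabla G(t)*f\|_{C^{1/2}}\le Ct^{-3/4}\|f\|_{L^\infty}$. The Arzel\`a-Ascoli theorem gives the compactness.

By the analytic Fredholm theorem, the spectrum of $\mathcal L$ outside the closed disc of radius ${\rm e}^{-1/2}$ consists of isolated eigenvalues of finite algebraic multiplicity. We fix $\eta\in(\frac14,\frac12)$ such that no eigenvalue has modulus ${\rm e}^{-\eta}$. Let $P_s$ and $P_u$ be the spectral projections associated with the inside and the outside of that circle. The range of $P_u$ is finite dimensional. By density, there is a finite dimensional space $E\subset X$ of smooth compactly supported pairs that $P_u$ maps isomorphically onto its range.

{\sl Third step : choice of the initial data.} For a sequence $w=(w_k)_{k\ge0}$ in $X$, let $[w]:=\sup_k{\rm e}^{\eta k}\|w_k\|$. Given $g\in X$ and a sequence $f$ with $[f]<\infty$, there is a unique sequence $w$ such that
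\[
w_{k+1}=\mathcal Lw_k+f_k\,,\qquad w_0\in g+E\,,\qquad[w]<\infty\,,
\]
and it satisfies $[w]\le C(\|g\|+[f])$. Indeed, one must have
\[
P_uw_k=-\sum_{j\ge k}\mathcal L^{k-j-1}P_uf_j\,.
\]
For $k=0$ this determines $w_0-g\in E$, and $P_sw_k$ is then obtained by forward iteration. The estimate follows by summing geometric series.

Take $g:=(\chi(\cdot/R)-1)W_*$, where $0\le\chi\le1$ is a smooth radial cut-off function equal to $1$ near the origin. Then $\|g\|\to0$ as $R\to\infty$. If $R$ is large and $\alpha T$ is small, \eqref{N} and the contraction principle provide a sequence with $w_0\in g+E$,
\[
w_{k+1}=\mathcal Lw_k+\mathcal N(w_k,\alpha T{\rm e}^{-k})\qquad\text{and}\qquad[w]\le C(\|g\|+\alpha T)\,.
\]
Thus $W_k:=W_*+w_k$ satisfies
\[
W_{k+1}=\mathcal F(W_k,\alpha T{\rm e}^{-k})\,,\qquad W_0=\chi(\cdot/R)\,W_*+w_E\,,
\]
where $w_E\in E$ is as small as we wish.

All the elements of $E$ are supported in a fixed ball, on which $\chi(\cdot/R)=1$ for large $R$. On that ball, $U\ge c$ and $\xi\cdot\nabla V\le-c|\xi|^2$, while the vector component of $w_E$ is bounded by $C\|w_E\|\,|\xi|$. So, for $R$ large and $\alpha T$ small, the first component of $W_0$ is non-negative and the second one points towards the origin. It follows that $R_{1/\sqrt T}W_0=(u_0,\nabla v_0)$ for some non-negative radial $u_0,v_0\in C_c^\infty(\R^d)$.

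Let $t_k:=T(1-{\rm e}^{-k})$. We rescale the solution of the first step with parameters $(W_k,\alpha T{\rm e}^{-k})$ to the time interval $[t_k,t_{k+1}]$. The pieces match, and they form a solution $(u,F)$ of \eqref{mild} on $[0,T)$ with $\beta=\alpha$. Let $v$ solve \eqref{KSv} with datum $v_0$. Then $F=\nabla v$, because both solve the same linear equation. By parabolic regularity and the maximum principle, $(u,v)$ is the non-negative classical solution issued from $(u_0,v_0)$.

Put $\rho:=(|x|^2+T-t)^{1/2}$. Since $\|w_k\|\le C{\rm e}^{-\eta k}$, the smooth dependence of the first step gives, after undoing the scaling,
\begin{equation}\label{eta}
\rho\,|u-u_*|+|\nabla v-\nabla v_*|\le C\,(T-t)^{\eta-\frac12}\,.
\end{equation}
This implies \eqref{conv}.

{\sl Fourth step : the final profile.} The difference $u-u_*$ solves the heat equation with a bounded datum and with the source $-\nabla\cdot H$, where $H:=u\nabla v-u_*\nabla v_*$. We have $u_*\le C\rho^{-2}$ and $|\nabla v_*|\le C\rho^{-1}$. Hence \eqref{eta} gives $|H(x,t)|\le C\,\omega(x,T-t)$, with
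\[
\omega(x,\mu):=\frac{\mu^{\eta-\frac12}}{|x|^2+\mu}+\frac{\mu^{2\eta-1}}{(|x|^2+\mu)^{1/2}}\,.
\]
As $d\ge3$, the convolution of $|x|^{-k}$, $k=1,2$, with any centered Gaussian probability density is at most $C|x|^{-k}$. Therefore
\[
|\nabla G(\tau)|*\omega(\cdot,\mu)\le C\,\tau^{-\frac12}\,\omega(\cdot,\mu)\,.
\]
Moreover, $\omega$ decreases in $\mu$. Consequently, for $0<\tau<t<T$,
\[
\big(|\nabla G(\tau)|*|H(t-\tau)|\big)(x)\le C\,\tau^{-\frac12}\,\omega(x,\tau)\,.
\]
Because $\frac14<\eta<\frac12$, the right hand side is integrable in $\tau$ on $(0,\infty)$, with integral $C(|x|^{2\eta-2}+|x|^{4\eta-2})$. Duhamel's formula then gives
\[
|u(x,t)-u_*(x,t)|\le C\,(1+|x|^{-\frac32})\,,\qquad 0\le t<T\,.
\]
By dominated convergence in the same formula, $u-u_*$ has a limit as $t\to T$ for each $x\ne0$. Since $u_*\le C|x|^{-2}$ and $u_*(x,t)\to A|x|^{-2}$, the remaining assertions follow.
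\end{proof}

\begin{remark}
The solutions of Theorem \ref{th:finite} blow up only at the origin, and no mass concentrates there. They remain bounded in $L^r(\R^d)$ for every $1\le r<d/2$, whereas $u(\cdot,T)\notin L^{d/2}(\R^d)$. Their final profile has the exponent $2$ found in \cite{SW} for $\e=0$. Its constant $A$ is strictly larger than that of the singular steady state.
\end{remark}

\begin{remark}
The third step applies to any small $g\in X$, so the blow-up is stable under radial perturbations up to finitely many directions. We do not determine the number of these directions, and we do not treat bounded domains.
\end{remark}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{lm:wp}]
We take $p\in C[0,\tau]$ as the only unknown. It determines $a=a_0-\int_0^sp$ and $n=\nu a+sp$, and then $b$ through the linear ODE
\[
(\theta+\lambda s)\,b'=\nu\lambda b-\ell n\,,\qquad b(0)=b_0\,.
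\]
For $\tau\le1$, the maps $p\mapsto a,n,b$ are affine, with Lipschitz constant at most $C\tau$ in the sup norm. The first equation in \eqref{family} becomes
\[
p(s)=2\gamma\int_0^1b((1-t)s)\,n(ts)\,dt-4\lambda\,n(s)\,.
\]
For small $\tau$, the right hand side is a contraction on a ball of $C[0,\tau]$, uniformly for bounded parameters. It is polynomial in $(p,a_0,b_0)$ and continuous in $(\lambda,\gamma,\ell)$. This gives local existence, uniqueness and the stated dependence on the parameters.

Suppose now that the solution is known on $[0,\tau]$, and let $s\in[\tau,2\tau]$. In the product $b(s-t)n(t)$, at least one factor is evaluated in $[0,\tau]$ and is known. Therefore
\begin{equation}\label{app}
(s+4\lambda s^2)\,p=2\gamma\,b*n-4\lambda\nu s\,a
\end{equation}
is a linear Volterra equation of the second kind for $p$ on $[\tau,2\tau]$, with bounded kernel. It has a unique continuous solution, which depends on the parameters in the same way. Repeating the argument, we obtain the solution on $[0,\infty)$. Finally, $a$ and $b$ are of class $C^1$, so the right hand side of \eqref{app} is of class $C^1$, and $p\in C^1(0,\infty)$.
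\end{proof}

\end{document}
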